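# Sequential equilibria in Õ(1/ε) tree traversals, and constant-round refereed games in PSPACE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Farina, Kroer and Sandholm (2017) asked whether the trembles in an iterative game solver can be driven to zero while keeping fast convergence at every information set. The standard guarantees divide by the smallest reach probability, so they require $\varepsilon^{-\Theta(d)}$ iterations in a game of depth $d$. We make the dependence on that probability polylogarithmic. In every two-player zero-sum game with perfect recall and $n$ sequences, conditional regret $\varepsilon$ at all information sets is reached in $\tilde O(\sqrt n\,d^2/\varepsilon)$ linear-time traversals. The outputs accumulate only at sequential equilibria, and for generic payoffs only at extensive-form perfect equilibria. If the players alternate a bounded number of times, a second algorithm removes the polynomial dependence on $n$. This improves the known bounds even for Nash equilibrium. It also implies $\mathrm{RG}(r)=\mathrm{PSPACE}$ for every constant $r\ge2$, settling the cases left open by Feige and Kilian (1997).

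## 1. Results

### 1.1 Setting

Let $\Gamma$ be a finite two-player zero-sum extensive-form game with perfect recall. It has $N$ nodes, leaf set $\Omega$, and payoffs $u(\omega)\in[-1,1]$ to player 1. Without loss of generality, every nonterminal node has at least two children and all chance probabilities are positive. Let $c(h)$ be the product of the chance probabilities on the path to $h$, and let $c_{\min}=\min_h c(h)$.

A *sequence* is a pair $s=Ia$ of an information set and an action. There are $n\le N$ sequences, at most $A$ actions per information set, and at most $d\ge1$ player moves on a path.

For a fully mixed behavioral profile $\sigma$, the *conditional regret* at $I$ is the most that the owner of $I$ can gain, conditional on reaching $I$, by changing her behavior at $I$ and at her later information sets. Let $\mathrm{gap}(\sigma)$ be its maximum over all $I$. This is the measure of refinement used in [FKS17]. A profile with gap at most $\varepsilon$ is in particular an $\varepsilon$-Nash equilibrium.

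A *perturbation* assigns numbers $p_{Ia}>0$ with $\sum_a p_{Ia}\le 1/2$ for each $I$. The perturbed game $\Gamma_p$ requires $\sigma_{Ia}\ge p_{Ia}$. Define $\mathrm{gap}_p$ like $\mathrm{gap}$, allowing only deviations in $\Gamma_p$. In $\Gamma_p$ every node is reached with probability at least
$$w=\min_{\omega\in\Omega}\ c(\omega)\prod_{s\text{ on the path to }\omega}p_s .$$
In particular $|\Omega|\le1/w$, $N\le 2/w$ and $d\le\log_2(1/w)$.

The game has *$k$ rounds* if its information sets can be labeled $1,\dots,k$ so that labels never decrease along a path and each label belongs to one player. Chance moves, private information and the number of moves within a round are unrestricted.

A *traversal* means $O(N)$ real operations (arithmetic, comparison, exp, log). This is the cost of one iteration of counterfactual regret minimization (CFR).

### 1.2 What is new

**Theorem 1.** Let $p$ be a perturbation, $0<\varepsilon\le1$, and $L=2+\log\frac1{\varepsilon w}$. A profile of $\Gamma_p$ with $\mathrm{gap}_p\le\varepsilon$ can be computed deterministically, storing $O(N)$ numbers, in

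* **(a)** $O(\sqrt n\,L^2/\varepsilon)$ traversals, for every game;
* **(b)** $(CL)^{2k+2}/\varepsilon$ traversals, for games with $k$ rounds, where $C$ is an absolute constant.

**Theorem 2.** A fully mixed profile with $\mathrm{gap}\le\varepsilon$ in the *unperturbed* game can be computed within the same bounds, with
$$L=O\big(d\log(dA/\varepsilon)+\log(1/c_{\min})\big).$$
Run the algorithm for $\varepsilon=1,\frac12,\frac14,\dots$. Every limit point of the outputs, together with their Bayesian beliefs, is a sequential equilibrium. For a fixed game form and all payoff vectors outside a lower-dimensional semialgebraic set, every limit profile is an extensive-form perfect equilibrium (EFPE).

Thus in any fixed game the gap after $T$ traversals is $O(\log^2T/T)$. If $k$ is constant and $d$ and $\log(1/c_{\min})$ are polylogarithmic in $N$, the total time is $N\,\mathrm{polylog}(N/\varepsilon)/\varepsilon$.

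In a *refereed game*, a polynomial-time verifier with private coins talks privately with two competing provers. On yes-instances one prover can force acceptance with probability at least $c_1$. On no-instances the other can hold it to at most $c_0$. The thresholds are efficiently computable and $c_1-c_0$ is at least an inverse polynomial. The class $\mathrm{RG}(r)$ allows $r$ messages to be exchanged with each prover.

**Theorem 3.** $\mathrm{RG}(r)=\mathrm{PSPACE}$ for every constant $r\ge2$. The upper bound also holds with polynomially many messages, provided the fixed schedule of prover messages switches between the provers only a constant number of times.

### 1.3 Best previous results

**Refinements.** Exact refinements can be computed in polynomial time by high-precision linear programming [MS10, FG17]. The poor scalability of that approach motivated [FKS17], which reduces the Nash gap of $\Gamma_p$ at rate $T^{-1/2}$. Smoothing gives rate $T^{-1}$ [KFS17]. Converting a Nash gap into conditional regret costs a factor of up to $1/w$. The trembles must be $O(\varepsilon)$, so these guarantees give $\varepsilon^{-\Theta(d)}$ traversals.

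Bernasconi, Marchesi and Trovò [BMT24] and Ren et al. [R+25] use vanishing trembles and give asymptotic convergence results for EFPE. They do not bound the time to reach gap $\varepsilon$ by a polynomial in the game size and $1/\varepsilon$.

Konicki, Chakraborty and Wellman [KCW26] state a regret-matching guarantee for the weaker notion of perfect Bayesian equilibrium. Their argument bounds the conditional regret of an averaged profile by the average conditional regret. I could not verify that step, since conditional regret is not convex in the profile, and I do not use it.

**Nash equilibrium.** The best general traversal bound I know at rate $1/\varepsilon$ is $O(\log|\mathcal V|/\varepsilon)$, where $|\mathcal V|$ counts reduced pure strategies [FKF24]. The factor $\log|\mathcal V|$ can be of order $n$ at constant depth, and it is the optimal complexity parameter for learning against an adversary [S+26]. Bounds polylogarithmic in the size were known in special cases, including matrix games [Nem04] and box–simplex games [She17]. Gutoski and Wu [GW13] gave a parallel algorithm for $k=2$ with polynomial dependence on $1/\varepsilon$.

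**Refereed games.** Feige and Kilian [FK97] proved that $\mathrm{RG}(2)=\mathrm{PSPACE}$ and that polynomially many messages give $\mathrm{EXP}$. Gutoski and Wu handled one switch between the provers and recorded $\mathrm{RG}(r)$ for $r>2$ as open. I know of no later resolution.

**Scope.** The algorithms below are solvers that control both players. They are not regret minimizers against an adversary. Their constants are unoptimized, and I make no empirical claim. For nongeneric payoffs, the limits are proved sequential but not perfect.

## 2. A regularized game

We use the sequence form. A profile is $v=(x,y)$, where $v_s$ is the product of the owner's action probabilities up to and including $s$. Write $s^-$ or $I^-$ for the owner's preceding sequence, with $v_\varnothing=1$. The profiles of $\Gamma_p$ form the polytope $Z=X\times Y$ given by
$$\sum_a v_{Ia}=v_{I^-},\qquad v_s\ge p_sv_{s^-}.$$
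Let $x(h),y(h)\in[w,1]$ be the coordinates of the two players' last sequences before $h$. Node $h$ is reached with probability $P_v(h)=c(h)x(h)y(h)$. Put $S[f]=\sum_{\omega\in\Omega}c(\omega)f(\omega)$. Then
$$S[xy]=1\qquad\text{for all }x\in X,\ y\in Y. \tag{1}$$
For a direction $\dot v=(\dot x,\dot y)$ tangent to the affine hull of $Z$, we use the same notation with $\dot v_\varnothing=0$. All gradients and operators are viewed as linear functionals on these directions.

Set $\tau=\varepsilon/(4L)$ and define
$$u^v(\omega)=u(\omega)-\tau\log\frac{x(\omega)}{y(\omega)},\qquad 
\langle G(v),\dot v\rangle=-S\big[u^v(\dot x\,y-x\,\dot y)\big].$$
Then $|u^v-u|\le\varepsilon/4$ and $|u^v|\le2$, and $G(v)$ costs one traversal. This is the entropic reward transformation of [P+21], also studied as a "bidilated" regularizer in [LFO25]. Its strength at an information set scales with the probability of reaching that set.

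Since $G$ is continuous and $Z$ is compact and convex, there is $v^*\in Z$ with
$$\langle G(v^*),v-v^*\rangle\ge0\qquad\text{for all }v\in Z. \tag{2}$$
With $u^*=u^{v^*}$, this reads $S[u^*xy^*]\le S[u^*x^*y]$. So **$v^*$ is an exact equilibrium of $\Gamma_p$ for the payoffs $u^*$**.

Let $\varphi(t)=t\log t$, and let $\kappa(s,t)=s\log(s/t)-s+t$ be its Bregman divergence. For $s,t\in[w,1]$ we have $|\varphi'(t)|\le L$ and
$$(\sqrt s-\sqrt t)^2\le\kappa(s,t)\le L(\sqrt s-\sqrt t)^2. \tag{3}$$
To check (3), put $r=\sqrt{s/t}$. Then $\kappa/t-(r-1)^2=2r(r\log r-r+1)\ge0$. For $r\le1$, Taylor's theorem bounds this by $(r-1)^2$. For $r\ge1$ it is at most $(1+2\log r)(r-1)^2$. That claim is equivalent to $2(2r-1)\log r\le(r-1)(3r-1)$, which follows from $\log r\le(r-1/r)/2$.

Define
$$J(v,v')=S\big[y'\kappa(x,x')+y\,\kappa(x',x)+x'\kappa(y,y')+x\,\kappa(y',y)\big].$$

**Lemma 4.** For all $v\in Z$, $\ \langle G(v),v-v^*\rangle\ge\tau J(v,v^*)$.

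*Proof.* Substitution gives
$$\langle G(v)-G(v'),v-v'\rangle=\tau S\Big[(xy'-x'y)\log\frac{xy'}{x'y}\Big].$$
The right side equals $\tau J(v,v')$, because the linear terms of $\kappa$ cancel by (1). Take $v'=v^*$ and use (2). ∎

Put $\delta=\varepsilon w/(8d)$ and $\zeta=w\delta^2/2$. Note that $\log(1/\zeta)=O(L)$.

**Lemma 5.** If $v\in Z$ and $J(v,v^*)\le\zeta$, then the behavioral profiles satisfy $\|\sigma_I-\sigma_I^*\|_1\le\delta$ for all $I$, and $\mathrm{gap}_p(\sigma)\le\varepsilon$.

*Proof.* By (1) and the chain rule for relative entropy,
$$S[y\,\kappa(x^*,x)]=\sum_{I\text{ of player 1}}P_{(x^*,y)}(I)\,\mathrm{KL}(\sigma_I^*\|\sigma_I).$$
The same holds for player 2. Each reach probability is at least $w$, so Pinsker's inequality gives the first claim.

Changing every local distribution by at most $\delta$ in $\ell_1$ changes the leaf distribution by at most $d\delta$ in $\ell_1$, as one sees by coupling the plays move by move. Hence under $u^*$ no deviation from $\sigma$ in $\Gamma_p$ gains more than $4d\delta$. By perfect recall, a deviation starting at $I$ gains $P_v(I)$ times its conditional gain. The conditional gain is therefore at most $4d\delta/w=\varepsilon/2$. Replacing $u^*$ by $u$ adds at most $\varepsilon/2$. ∎

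It remains to make $J$ exponentially small in $L$ without paying any power of $1/w$.

## 3. Arbitrary games: proof of Theorem 1(a)

We follow a barrier path, as in interior-point methods [NN94]. In a suitable local norm, the operator has condition number $O(1/\tau)$ along the entire path, and this norm can be inverted in one traversal. First-order steps can then replace Newton steps.

### 3.1 The local norm

Define the slacks $z_s(v)=v_s-p_sv_{s^-}$ and the barrier $B=-\sum_s\log z_s$. Call $v$ *interior* if all its slacks are positive. For interior $v$ and $\theta>0$, set
$$\|\dot v\|_{v,\theta}^2=\theta\tau\,S\Big[\frac yx\dot x^2+\frac xy\dot y^2\Big]+\sum_s\frac{z_s(\dot v)^2}{z_s(v)^2}.$$
A star denotes the dual norm. By Cauchy–Schwarz,
$$\|\nabla B(v)\|^*_{v,\theta}\le\sqrt n,\qquad \|\theta G(v)\|^*_{v,\theta}\le3\sqrt{\theta/\tau}. \tag{4}$$

**Lemma 6.** Fix an interior point $\hat v$ and write $\|\cdot\|=\|\cdot\|_{\hat v,\theta}$. Let $\mathcal B$ be the closed ball of radius $1/4$ around $\hat v$ in the affine hull of $Z$.

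1. Every $v\in\mathcal B$ is interior, and $\frac12\|\cdot\|^2\le\|\cdot\|_{v,\theta}^2\le2\|\cdot\|^2$.
2. On $\mathcal B$, the operator $\theta G+\nabla B$ is $\frac12$-strongly monotone and $(6/\tau)$-Lipschitz with respect to $\|\cdot\|$.
3. The vector representing a given linear functional in the inner product of $\|\cdot\|$ can be computed in one traversal.

*Proof.* (1) If $\|\dot v\|\le1/4$, then $|z_s(\dot v)|\le z_s(\hat v)/4$. Since $v_s=z_s(v)+p_sv_{s^-}$, induction from the root gives $|\dot v_s|\le\hat v_s/4$. So each coefficient $y/x$, $x/y$ and $z_s^{-2}$ changes by a factor in $[1/2,2]$.

(2) Let $\mathbb E$ be expectation over leaves under $P_v$. Put $\alpha=\dot x/x$ and $\beta=\dot y/y$, and define $\alpha',\beta'$ likewise for a second direction $\dot v'$. Differentiating $G$ gives
$$\langle DG(v)\dot v,\dot v'\rangle=\tau\,\mathbb E[(\alpha-\beta)(\alpha'-\beta')]+\mathbb E[u^v(\alpha\beta'-\alpha'\beta)].$$
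Differentiating (1) in both $x$ and $y$ gives $\mathbb E[\alpha\beta']=\mathbb E[\alpha'\beta]=0$. The Jacobian of $\theta G+\nabla B$ is therefore the inner product of $\|\cdot\|_{v,\theta}$ plus a skew-symmetric form. That form is bounded in absolute value by
$$2\theta\sqrt{\mathbb E[\alpha^2+\beta^2]}\sqrt{\mathbb E[\alpha'^2+\beta'^2]}\le\frac2\tau\|\dot v\|_{v,\theta}\|\dot v'\|_{v,\theta}.$$
Integrate along segments and apply part 1.

(3) We must minimize $\frac12\|\dot v\|^2-\langle g,\dot v\rangle$ subject to $\sum_a\dot v_{Ia}=\dot v_{I^-}$. The squared norm has the form
$$\sum_s\big[a_s\dot v_s^2+b_s(\dot v_s-p_s\dot v_{s^-})^2\big],\qquad a_s\ge0,\quad b_s>0.$$
Work from the bottom of each player's sequence tree. Inductively, the optimal cost below $s$ is a convex quadratic in $\dot v_s$. Given $\dot v_{I^-}$, the problem at $I$ is a separable, strictly convex quadratic with one linear constraint. A single Lagrange multiplier solves it in time linear in the number of actions. The minimizer is affine in $\dot v_{I^-}$, and the optimal value is again a convex quadratic. A top-down pass recovers $\dot v$. ∎

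### 3.2 The algorithm

Let $v_0$ distribute the unconstrained probability at each information set uniformly. Then $z_s(v_0)\ge w/(2n)$. Define
$$g_0=G(v_0)+\nabla B(v_0)/\tau,\qquad F_{\theta,\mu}=\theta(G-\mu g_0)+\nabla B,$$
so that $F_{\tau,1}(v_0)=0$. Put $\rho=1/40$, $\gamma=\rho/(12\sqrt n)$ and $\eta=\tau/12$. Let $C_0$ be a sufficiently large absolute constant.

Start at $v_0$ with $(\theta,\mu)=(\tau,1)$.

* **Phase 1.** Repeatedly multiply $\mu$ by $1-\gamma$, until $\mu\le e^{-C_0L}$.
* **Phase 2.** Repeatedly multiply $\theta$ by $1+\gamma$, until $\theta\ge e^{C_0L}$.

After each parameter change, freeze the norm $\|\cdot\|=\|\cdot\|_{\hat v,\theta}$ at the current point $\hat v$. Identify $F=F_{\theta,\mu}$ with its representing vector. Starting from $\hat v$, perform $\lceil8/\eta\rceil$ extragradient steps [Kor76]:
$$\tilde v=v-\eta F(v),\qquad v^+=v-\eta F(\tilde v).$$
There are $O(\sqrt nL)$ parameter changes. The total cost is $O(\sqrt nL/\tau)=O(\sqrt nL^2/\varepsilon)$ traversals.

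### 3.3 Correctness

We maintain the following invariant: *the current operator has an interior zero $\bar v$ with $\|\hat v-\bar v\|_{\hat v,\theta}\le\rho$.* It holds initially.

Consider a parameter change, and let $F$ be the new operator.

* In Phase 1, $F(\bar v)=\gamma(\tau G(\bar v)+\nabla B(\bar v))$.
* In Phase 2, $F(\bar v)=-\gamma\nabla B(\bar v)$.

By (4), both have dual norm at most $4\gamma\sqrt n$ in the local norm at $\bar v$. In the new frozen norm we have $\|\hat v-\bar v\|\le2\rho$, so Lemma 6(1) gives $\|F(\bar v)\|^*\le6\gamma\sqrt n=\rho/2$.

Let $\bar v'$ solve the variational inequality for $F$ on $\mathcal B$. Strong monotonicity gives
$$\tfrac12\|\bar v'-\bar v\|^2\le\langle F(\bar v')-F(\bar v),\bar v'-\bar v\rangle\le\tfrac\rho2\|\bar v'-\bar v\|.$$
Thus $\|\bar v'-\hat v\|\le3\rho<1/4$. So $\bar v'$ lies inside $\mathcal B$ and is a zero of $F$.

Suppose $\|v-\bar v'\|\le3\rho$. The map $\eta F$ is $\frac12$-Lipschitz on $\mathcal B$, so $\|\tilde v-\bar v'\|\le4.5\rho$, and both $v$ and $\tilde v$ lie in $\mathcal B$. Also $\|v^+-\tilde v\|\le\frac12\|v-\tilde v\|$. Hence
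$$\begin{aligned}
\|v^+-\bar v'\|^2&=\|v-\bar v'\|^2-2\eta\langle F(\tilde v),\tilde v-\bar v'\rangle+\|v^+-\tilde v\|^2-\|v-\tilde v\|^2\\
&\le\|v-\bar v'\|^2-\eta\|\tilde v-\bar v'\|^2-\tfrac34\|v-\tilde v\|^2\\
&\le(1-\eta/2)\|v-\bar v'\|^2 .
\end{aligned}$$
After $\lceil8/\eta\rceil$ steps the distance is at most $3\rho e^{-2}<\rho/2$. Passing to the norm at the new point costs a factor of at most $\sqrt2$. This restores the invariant.

At termination, $G(\bar v)=\mu g_0-\nabla B(\bar v)/\theta$. Moreover,
$$\langle-\nabla B(\bar v),\bar v-v^*\rangle=\sum_s\Big(1-\frac{z_s(v^*)}{z_s(\bar v)}\Big)\le n,\qquad 
|\langle g_0,\bar v-v^*\rangle|\le8+\frac{2n^2}{\tau w}.$$
Lemma 4 now gives $J(\bar v,v^*)\le e^{O(L)}(\mu+1/\theta)$.

By the invariant, each leaf coordinate $x(\omega),y(\omega)$ of $\hat v$ is within $(\theta\tau w)^{-1/2}$ of that of $\bar v$. The function $J$ is $e^{O(L)}$-Lipschitz in these coordinates on $[w,1]$. Therefore
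$$J(\hat v,v^*)\le e^{O(L)}(\mu+\theta^{-1/2})\le\zeta$$
for large enough $C_0$. Lemma 5 completes the proof. ∎

## 4. Boundedly many rounds: proof of Theorem 1(b)

We construct a function $R(x,y)$, jointly convex in both strategies, whose Bregman divergence is comparable to a squared Hellinger distance between distributions of play. Coupling the two players in the regularizer is an idea of Sherman [She17] for box–simplex games.

### 4.1 Hellinger geometry

For $0\le\ell\le k$, stop each path at its first node that is a leaf or a decision node with label greater than $\ell$. Let $K_\ell$ be the set of stopping nodes, and put $S_\ell[f]=\sum_{h\in K_\ell}c(h)f(h)$. Then $S_k=S$, and $S_\ell[xy]=1$ for all profiles. For $v,v'\in Z$ define
$$H_\ell^2=S_\ell\big[(\sqrt{xy}-\sqrt{x'y'})^2\big]=2-2S_\ell\big[\sqrt{xx'yy'}\big],$$
$$a_\ell=S_\ell\big[(y+y')(\sqrt x-\sqrt{x'})^2\big],\qquad b_\ell=S_\ell\big[(x+x')(\sqrt y-\sqrt{y'})^2\big].$$
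Each $H_\ell$ obeys the triangle inequality. By Cauchy–Schwarz, $0=H_0\le H_1\le\dots\le H_k\le\sqrt2$. The second formula for $H_\ell^2$ gives the cut-and-paste identity familiar from communication complexity [BJKS04]:
$$H_\ell\big((x,y),(x',y')\big)=H_\ell\big((x,y'),(x',y)\big). \tag{5}$$

**Lemma 7.** For $1\le\ell\le k$:

1. $a_\ell,b_\ell\le2H_\ell^2$ and $H_\ell^2\le a_\ell+b_\ell$.
2. If player 1 owns round $\ell$, then $b_\ell=b_{\ell-1}$. If player 2 owns it, then $a_\ell=a_{\ell-1}$.
3. $S_\ell[\,|x-x'||y-y'|\,]\le4H_\ell H_{\ell-1}$.
4. $H_k^2\le J\le4LH_k^2$.

*Proof.* (1) Since $y+y'\ge2\sqrt{yy'}$, we have $a_\ell=4-2S_\ell[(y+y')\sqrt{xx'}]\le2H_\ell^2$. The same holds for $b_\ell$, and both bounds hold for $\ell=0$ too. For the other inequality, write
$$\sqrt{xy}-\sqrt{x'y'}=\tfrac12(\sqrt x-\sqrt{x'})(\sqrt y+\sqrt{y'})+\tfrac12(\sqrt y-\sqrt{y'})(\sqrt x+\sqrt{x'})$$
and apply $(s+t)^2\le2s^2+2t^2$ twice.

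(2) Suppose player 1 owns round $\ell$. Between $g\in K_{\ell-1}$ and the nodes $h\in K_\ell$ at or below it, only chance and player 1 move. So $y(h)=y(g)$ and $\sum_hc(h)x(h)=c(g)x(g)$, and likewise for $v'$. The other case is symmetric.

(3) Write $|x-x'||y-y'|$ as the product of $|\sqrt x-\sqrt{x'}|(\sqrt y+\sqrt{y'})$ and $|\sqrt y-\sqrt{y'}|(\sqrt x+\sqrt{x'})$. Cauchy–Schwarz bounds the sum by $2\sqrt{a_\ell b_\ell}$. Apply parts 1 and 2.

(4) By inequality (3), $a_k+b_k\le J\le L(a_k+b_k)$. Apply part 1. ∎

Part 3 is the key point. The interaction between the players at round $\ell$ always contains a factor from round $\ell-1$. We can therefore make it small by weighting earlier rounds more heavily.

Set $q=2^{10}L$ and $\lambda_\ell=q^{2(k-\ell)}$. Define
$$H^2=\sum_{\ell=1}^k\lambda_\ell H_\ell^2,\qquad Q(v,v')=\sum_{\ell=1}^k\lambda_\ell S_\ell[\,|x-x'||y-y'|\,].$$
The distance $H$ obeys the triangle inequality and (5), and $H_k^2\le H^2\le2\lambda_1H_k^2$. Lemma 7(3) and Cauchy–Schwarz give
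$$Q\le\frac4q\sum_\ell\sqrt{\lambda_\ell}H_\ell\,\sqrt{\lambda_{\ell-1}}H_{\ell-1}\le\frac4qH^2. \tag{6}$$

### 4.2 The regularizer

Let $R=\sum_{\ell=1}^k\lambda_\ell R_\ell$, where
$$R_\ell(x,y)=\begin{cases}S_\ell[y\,\varphi(x)]&\text{if player 1 owns round }\ell,\\ S_\ell[x\,\varphi(y)]&\text{otherwise.}\end{cases}$$
Write $D(v',v)=R(v')-R(v)-\langle\nabla R(v),v'-v\rangle$.

**Lemma 8.** $\frac14H^2\le D\le2LH^2$. Consequently $J/(16L)\le D\le4L\lambda_1J$.

*Proof.* The Bregman divergence of the two-variable function $y\varphi(x)$ is
$$\tfrac12(y+y')\kappa(x',x)+\tfrac12(y'-y)\big[\varphi(x')-\varphi(x)+\varphi'(x)(x'-x)\big].$$
The second term has absolute value at most $L|x-x'||y-y'|$. Suppose player 1 owns round $\ell$. By (3) and Lemma 7, the $S_\ell$-sum of the first term is at least $a_\ell/2\ge H_\ell^2/2-H_{\ell-1}^2$ and at most $La_\ell/2\le LH_\ell^2$. Player 2's rounds are symmetric. Summing with weights $\lambda_\ell$ and using (6) gives
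$$\Big(\frac12-\frac1{q^2}-\frac{4L}q\Big)H^2\le D\le\Big(L+\frac{4L}q\Big)H^2.$$
The comparison with $J$ follows from Lemma 7(4). ∎

Write $\Psi=G+\nabla R=(\Psi_1,\Psi_2)$, split by player. Define
$$E(v,v')=\Psi(v)-\big(\Psi_1(x,y'),\,\Psi_2(x',y)\big).$$
This is the error made when each player uses the opponent's strategy from $v'$.

**Lemma 9.** For $v,v',v''\in Z$,
$$|\langle E(v,v'),v''-v\rangle|\le\tfrac14\big(D(v,v')+D(v'',v)\big).$$

*Proof.* Player 1's part of $G$ is $\dot x\mapsto S[(\tau y\log x-yu-\tau\varphi(y))\dot x]$. The coefficient of $\dot x$ is $2$-Lipschitz in $y$. The corresponding coefficient in $\nabla R_\ell$ is $y\varphi'(x)$ or $\varphi(y)$, which is $L$-Lipschitz in $y$. Since $\lambda_k=1$ and $L\ge2$, inequality (6) gives
$$|\langle\Psi_1(x,y)-\Psi_1(x,y'),x''-x\rangle|\le2L\,Q\big(v,(x'',y')\big)\le\frac{8L}qH\big(v,(x'',y')\big)^2.$$
By (5) and the triangle inequality,
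$$H\big(v,(x'',y')\big)=H\big((x,y'),(x'',y)\big)\le H\big(v,(x,y')\big)+H\big(v,(x'',y)\big).$$
Now $H_\ell(v,(x,y'))^2\le b_\ell(v,v')\le2H_\ell(v,v')^2$, and similarly for the second term. Hence
$$H\big(v,(x'',y')\big)^2\le4\big(H(v,v')^2+H(v,v'')^2\big).$$
Adding the symmetric estimate for player 2 gives the bound $\frac{64L}q\big(H(v,v')^2+H(v,v'')^2\big)$. Since $64L/q=1/16$, Lemma 8 finishes the proof. ∎

### 4.3 The algorithm

Choose any $v^0=v^{-1}\in Z$. At step $t$, let $e^t=E(v^t,v^{t-1})$, and let $v^{t+1}\in Z$ satisfy
$$\Big\langle\big(\Psi_1(x^{t+1},y^t),\Psi_2(x^t,y^{t+1})\big)+e^t-\nabla R(v^t),\ v-v^{t+1}\Big\rangle\ge0\quad\text{for all }v\in Z. \tag{7}$$
The correction $e^t$ is in the style of forward-reflected splitting [MT20].

Condition (7) separates into one convex minimization per player. Player 1 minimizes a linear function plus
$$\tau S[y^t\varphi(x)]+\sum_{\ell\text{ of player 1}}\lambda_\ell S_\ell[y^t\varphi(x)].$$
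Expanding $\log x(h)$ along the path to $h$ turns her objective into a dilated entropy [HGPS10]:
$$\langle g,x\rangle+\sum_Ix_{I^-}W_I\sum_a\varphi(\sigma_{Ia}),\qquad 
W_I=\Big(\tau+\sum_{\substack{\ell\text{ of player 1}\\ \ell\ge\mathrm{label}(I)}}\lambda_\ell\Big)\sum_{h\in I}c(h)y^t(h).$$
Backward induction minimizes it. At $I$, let $f_a$ be $g_{Ia}$ plus the optimal values of the information sets with parent $Ia$. Minimize $\sum_a(f_a\sigma_{Ia}+W_I\varphi(\sigma_{Ia}))$ over the perturbed simplex. The solution is
$$\sigma_{Ia}=\max\{p_{Ia},\ \nu e^{-f_a/W_I}\}, \tag{8}$$
where the normalizer $\nu$ is found by sorting the breakpoints. Player 2 is symmetric. One step costs $O(N(k+\log N))$ operations, which is $O(kL)$ traversals.

### 4.4 Convergence

Put $D_t=D(v^*,v^t)$, $M_t=D(v^t,v^{t-1})$ and
$$\Phi_t=D_t+\langle e^t,v^*-v^t\rangle+\tfrac12M_t.$$
Lemma 9 gives $\frac34D_t\le\Phi_t\le\frac54(D_t+M_t)$.

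The first vector in (7) equals $\Psi(v^{t+1})-e^{t+1}$. Take $v=v^*$, and use Lemma 4 and the three-point identity for Bregman divergences:
$$\begin{aligned}
\tau J(v^{t+1},v^*)\le{}&D_t-D_{t+1}-M_{t+1}+\langle e^t,v^*-v^t\rangle\\
&-\langle e^{t+1},v^*-v^{t+1}\rangle+\langle e^t,v^t-v^{t+1}\rangle .
\end{aligned}$$
By Lemma 9, the last term is at most $(M_t+M_{t+1})/4$. Rearranging and applying Lemma 8,
$$\Phi_{t+1}\le\Phi_t-\tfrac14M_{t+1}-\frac{\tau}{4L\lambda_1}D_{t+1}\le\Phi_t-\frac\tau{5L\lambda_1}\Phi_{t+1}. \tag{9}$$
Also $\Phi_0\le8L\lambda_1$ and $J(v^t,v^*)\le22L\Phi_t$. So $J(v^t,v^*)\le\zeta$ after
$$O\Big(\frac{L\lambda_1}\tau\log\frac{L^2\lambda_1}\zeta\Big)=O\big(k\,q^{2k-2}L^3/\varepsilon\big)$$
steps. At $O(kL)$ traversals per step, the total is at most $(CL)^{2k+2}/\varepsilon$. Lemma 5 completes the proof. ∎

## 5. Vanishing trembles: proof of Theorem 2

Let $\xi=\varepsilon/(4d)$ and $p_{Ia}=\xi/|A(I)|$, where $A(I)$ is the action set at $I$. Apply Theorem 1 with accuracy $\varepsilon/2$. Since $w\ge c_{\min}(\xi/A)^d$, the parameter $L$ has the stated size.

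Any unconstrained deviation becomes feasible in $\Gamma_p$ after mixing each of its local distributions with the uniform one, with weight $\xi$. This changes its conditional payoff by at most $2d\xi=\varepsilon/2$. Hence $\mathrm{gap}(\sigma)\le\varepsilon$.

A limit of fully mixed profiles and their Bayesian beliefs is consistent in the sense of Kreps and Wilson [KW82]. Conditional regret is continuous in the profile and beliefs jointly, so it vanishes at the limit. The limit is therefore a sequential equilibrium.

For perfection we use a standard consequence of Hardt's triviality theorem [BCR98, §9.3], following the approach of Blume and Zame [BZ94]:

> If $\mathcal E\subseteq\mathbb R^m\times\mathbb R^l$ is semialgebraic, then for all $u$ outside a semialgebraic set of dimension less than $m$, the fiber of $\overline{\mathcal E}$ over $u$ equals the closure of the fiber $\mathcal E_u$.

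Let $\mathcal E$ consist of the triples $(u,\xi,\sigma)$ such that $u\in\mathbb R^\Omega$, $0<\xi\le1/2$, and $\sigma$ is an exact equilibrium for payoffs $u$ and perturbation $\xi/|A(I)|$. This set is semialgebraic.

Let $\bar\sigma$ be a limit of outputs. By Section 2, each output is within $\delta$ of a profile $\sigma^*$ with $(u^*,\xi,\sigma^*)\in\mathcal E$. As $\varepsilon\to0$, we have $\delta\to0$, $\xi\to0$ and $u^*\to u$. So $(u,0,\bar\sigma)\in\overline{\mathcal E}$.

For $u$ outside the exceptional set, it follows that $(0,\bar\sigma)\in\overline{\mathcal E_u}$. Thus $\bar\sigma$ is a limit of exact equilibria of perturbed games with the original payoffs, which is the definition of an EFPE. ∎

## 6. Refereed games: proof of Theorem 3

By [FK97], $\mathrm{PSPACE}=\mathrm{RG}(2)\subseteq\mathrm{RG}(r)$. We prove the upper bound. Here "poly" means polynomial in the input length.

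**The game.** Pad the protocol so that message lengths depend only on the input. Chance first selects all the verifier's coins. The provers then choose their messages in order. A prover's information set is its own transcript, so recall is perfect. Simultaneous messages are ordered arbitrarily, without being revealed to the other prover. The payoff is 1 for acceptance and 0 for rejection.

This game has polynomial depth and a constant number $k$ of rounds, with $k\le2r$ for $\mathrm{RG}(r)$. Nodes have names of polynomial length, and their information sets and payoffs are computable in polynomial time. Both $A$ and $1/c_{\min}$ are at most $2^{\mathrm{poly}}$.

Take $\varepsilon=(c_1-c_0)/4$. Then $L$ is polynomial. By Sections 4 and 5, polynomially many steps of (7) produce an $\varepsilon$-Nash equilibrium. Its expected payoff is within $\varepsilon$ of the value, so it decides the instance.

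**Precision.** The functions in (7) are bounded and Lipschitz on $Z$, with constants $2^{\mathrm{poly}}$. Suppose each update is replaced by a point of $Z$ whose behavioral probabilities are within $2^{-b}$ of the exact update. Then (7) holds up to an additive error $2^{\mathrm{poly}-b}$. Lemmas 8 and 9 hold for arbitrary points of $Z$, so (9) holds up to the same error. A polynomial $b$ makes the accumulated error negligible. To keep iterates exactly feasible, store them as
$$\sigma_{Ia}=p_{Ia}+(1-\xi)\frac{m_a}{\sum_{a'}m_{a'}},$$
with nonnegative integers $m_a$ of polynomial length.

**Space.** The tree has polynomial depth, so one step consists of polynomially many layers of numbers. Each number is obtained from earlier layers by one of the following:

* an arithmetic operation or a logarithm;
* a sum over at most $2^{\mathrm{poly}}$ indices, enumerable in polynomial space;
* the local minimization (8).

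All denominators and arguments of logarithms are at least $2^{-\mathrm{poly}}$. The local objective is $W_I$-strongly convex, with $W_I\ge\tau w$. Hence every operation is $2^{\mathrm{poly}}$-Lipschitz on the relevant range, and polynomially many bits per intermediate number suffice. To evaluate (8), shift $f$ so that $\min_af_a=0$ and find $\nu\in(0,1]$ by bisection.

Each number can therefore be computed in polynomial space, given access to the earlier layers. Recompute earlier numbers recursively whenever they are needed. The recursion has polynomial depth and uses polynomial space per level. The whole computation runs in polynomial space. ∎

**A limit on further improvement.** Consider any solver whose steps can be evaluated in layers as above. If it needed only $\mathrm{poly}(L,1/\varepsilon)$ steps on all games, the same proof would place refereed games with polynomially many messages in PSPACE. By [FK97], this would give $\mathrm{PSPACE}=\mathrm{EXP}$. Barring that collapse, no such solver can replace $\sqrt n$ in Theorem 1(a) by a polylogarithm, or make the bound in Theorem 1(b) jointly polynomial in $k$, $L$ and $1/\varepsilon$.

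## References

* [BCR98] J. Bochnak, M. Coste, M.-F. Roy. *Real Algebraic Geometry*. Springer, 1998.
* [BJKS04] Z. Bar-Yossef, T. S. Jayram, R. Kumar, D. Sivakumar. An information statistics approach to data stream and communication complexity. *JCSS*, 2004.
* [BMT24] M. Bernasconi, A. Marchesi, F. Trovò. Learning extensive-form perfect equilibria in two-player zero-sum sequential games. AISTATS 2024. See also arXiv:2208.08238.
* [BZ94] L. Blume, W. Zame. The algebraic geometry of perfect and sequential equilibrium. *Econometrica*, 1994.
* [FG17] G. Farina, N. Gatti. Extensive-form perfect equilibrium computation in two-player games. AAAI 2017.
* [FK97] U. Feige, J. Kilian. Making games short. STOC 1997.
* [FKF24] Z. Fan, C. Kroer, G. Farina. On the optimality of dilated entropy and lower bounds for online learning in extensive-form games. NeurIPS 2024.
* [FKS17] G. Farina, C. Kroer, T. Sandholm. Regret minimization in behaviorally-constrained zero-sum games. ICML 2017.
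* [GW13] G. Gutoski, X. Wu. Parallel approximation of min-max problems. *Computational Complexity*, 2013. arXiv:1011.2787.
* [HGPS10] S. Hoda, A. Gilpin, J. Peña, T. Sandholm. Smoothing techniques for computing Nash equilibria of sequential games. *Math. Oper. Res.*, 2010.
* [KCW26] C. Konicki, M. Chakraborty, M. Wellman. Computing perfect Bayesian equilibria, with application to empirical game-theoretic analysis. arXiv:2602.15233.
* [KFS17] C. Kroer, G. Farina, T. Sandholm. Smoothing method for approximate extensive-form perfect equilibrium. IJCAI 2017.
* [Kor76] G. Korpelevich. The extragradient method for finding saddle points and other problems. 1976.
* [KW82] D. Kreps, R. Wilson. Sequential equilibria. *Econometrica*, 1982.
* [LFO25] M. Liu, G. Farina, A. Ozdaglar. A policy-gradient approach to solving imperfect-information games with best-iterate convergence. ICLR 2025.
* [MS10] P. B. Miltersen, T. B. Sørensen. Computing a quasi-perfect equilibrium of a two-player game. *Economic Theory*, 2010.
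* [MT20] Y. Malitsky, M. Tam. A forward-backward splitting method for monotone inclusions without cocoercivity. *SIAM J. Optim.*, 2020.
* [Nem04] A. Nemirovski. Prox-method with rate of convergence $O(1/t)$ for variational inequalities. *SIAM J. Optim.*, 2004.
* [NN94] Y. Nesterov, A. Nemirovski. *Interior-Point Polynomial Algorithms in Convex Programming*. SIAM, 1994.
* [P+21] J. Perolat et al. From Poincaré recurrence to convergence in imperfect information games. ICML 2021.
* [R+25] H. Ren, X. Sun, T. Ma, J. Zhang, X. Wang. Last-iterate convergence in adaptive regret minimization for approximate extensive-form perfect equilibrium. arXiv:2508.07699.
* [S+26] A. Soleymani, Z. Fan, L. Ratliff, P. Jaillet, G. Farina. Tropical Gaussian anticoncentration: optimal instance-dependent bounds for online learning in extensive-form games. arXiv:2611.11877.
* [She17] J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. STOC 2017.
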